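\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\D}{\mathbb D}
\newcommand{\e}{\mathbf e}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\tT}{\widetilde T}
\newcommand{\moo}{\mathcal{MET}^{\,sec\,\le\,0}}
\newcommand{\mo}{\mathcal{MET}^{\,sec\,<\,0}}
\newcommand{\DIFF}{\mathit{DIFF}}
\newenvironment{st}[1]{\par\medskip\noindent{\bf #1.}\ \itshape}{\par\medskip}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1.}\ }{\hfill$\square$\par\medskip}

\title{Spaces of Nonpositively Curved Metrics\\ in Dimensions Four and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a closed negatively curved manifold of any dimension $n\ge4$, the spaces of negatively curved and of nonpositively curved metrics have infinitely many components. For $n\ge7$ their homotopy groups contain infinitely generated $p$-torsion for every prime $p$. The statements about nonpositive curvature also hold for manifolds of higher rank, and for those whose fundamental group is relatively hyperbolic or contains $\Z^{n-1}$.
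\end{abstract}

\section*{Section 0. Introduction.}

Throughout, $M$ is a closed connected smooth $n$-manifold. Its negatively curved and its nonpositively curved metrics, with the smooth topology, form spaces $\mo(M)\subset\moo(M)$. A metric $g$ has an orbit map $\Lambda_g(\phi)=\phi^*g$, defined on the diffeomorphism group $\DIFF(M)$. We write $A^\infty$ for the direct sum of countably many copies of an abelian group $A$.

Burns and Katok \cite[Question 7.1]{BK} asked whether $\mo(M)$ is connected. Farrell and Ontaneda \cite{FO1} showed that it is not when $n\ge10$. In \cite{FO2} they treated $\moo(M)$, assuming it nonempty and $\pi_1M$ word hyperbolic. They found infinitely many components for $n\ge10$, a subgroup $(\Z_2)^\infty$ in $\pi_1$ for $n\ge12$, and a subgroup $(\Z_p)^\infty$ in $\pi_{2p-4}$ for odd primes $p$ with $n>6p-5$. Their dimension bounds come from stable pseudoisotopy theory, and hyperbolicity is needed to compare boundaries at infinity. We use a different invariant, which has no stable range and which can also be defined in the presence of flats.

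\begin{st}{Main Theorem}
Let $n\ge4$ and $g_0\in\moo(M)$. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $\pi_1M$ is word hyperbolic, or hyperbolic relative to proper subgroups;
\item[(b)] $(M,g_0)$ has rank at least two;
\item[(c)] $\pi_1M$ contains $\Z^{n-1}$.
\end{enumerate}
Then, with $g_0$ as base point:
\begin{enumerate}
\item[(i)] $\moo(M)$ has infinitely many connected components;
\item[(ii)] if $n\ge5$, then $\pi_1\moo(M)$ contains $(\Z_2)^\infty$;
\item[(iii)] if $n\ge7$, then $\pi_{2p-4}\moo(M)$ contains $(\Z_p)^\infty$ for every odd prime $p$;
\item[(iv)] if $n\ge5$, then $\pi_{n-4}\moo(M)$ is not finitely generated, and it contains $\Z^\infty$ when $M$ is orientable or has rank one.
\end{enumerate}
All these components and classes come from $\Lambda_{g_0}$.
\end{st}

\noindent{\bf Remarks.}

\noindent{\bf 1.} Case (b) includes all flat manifolds, all locally symmetric spaces of higher rank, and all manifolds finitely covered by a Riemannian product, whatever the factors. Case (c) includes the nonpositively curved graph manifolds of dimension $n\ge4$.

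\noindent{\bf 2.} Items (ii) and (iii) are instances of Theorem 2.4. That theorem also shows that $\pi_k\moo(M)$ contains $(\pi^s_{k+1})^\infty$ for $k\ge1$ and $n\ge2k+7$, where $\pi^s_*$ denotes the stable homotopy groups of spheres.

\medskip
Since the classes lie on an orbit, they are present in every invariant subspace.

\begin{st}{Corollary}
For $M$ as above, (i)--(iv) hold for every nonempty $\DIFF(M)$-invariant subspace of $\moo(M)$. In particular, for every closed manifold of dimension at least four, $\mo(M)$ is empty or has infinitely many components.
\end{st}

The first assertion fails for $n=3$: the hyperbolic metrics on a closed $3$-manifold form a connected space, by Mostow rigidity and \cite{GMT}. We have not been able to remove the hypothesis on $M$ altogether. It enters only through Proposition 1.2.

\medskip
\noindent{\bf Questions.}

\noindent{\bf 1.} Does the Main Theorem hold in the remaining case, where $M$ has rank one and $\pi_1M$ is not relatively hyperbolic and contains no $\Z^{n-1}$?

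\noindent{\bf 2.} Do (ii) and (iii) hold for all $n\ge4$?

\medskip
The proof rests on the following observation. Let $\g$ be a deck transformation of the universal cover. In nonpositive curvature, the geodesic from $x$ to $\g x$ misses all other points $\g^lx$. Two metrics therefore give a loop in the complement of these points, and we measure how this loop links them as $x$ varies.

There are two difficulties. First, the linking must be confined to a compact set of points $x$, modulo the centralizer of $\g$. When there are flats, the geodesics of two metrics need not stay close, and on products we replace them by other paths. Second, we need diffeomorphisms on which the linking can be computed. We use the barbell diffeomorphisms of Budney and Gabai \cite{BG1,BG2}, in a position adapted to the computation.

The closest earlier work in degree $n-4$ concerns $\DIFF(M)$ itself. Budney and Gabai \cite{BG1} and Watanabe \cite{W} found infinitely many independent classes for $\bS^1\times\D^{n-1}$. Such classes survive in the diffeomorphism groups of hyperbolic manifolds \cite{BG2} and of oriented negatively curved $4$-manifolds \cite{N}. Our invariant $\theta$ counts ordered pairs of points on an arc, as does the scanning invariant of \cite{BG2}. That paper also points out a relation between linked barbells and the torsion found by Hatcher and Wagoner \cite{HW}. For the moduli space of nonpositively curved metrics on a product with a torus, see \cite{FJ}.

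Section 1 constructs the invariants and reduces their computation to a solid torus. Section 2 carries out the computation. Appendix A treats metrics without conjugate points.

\section*{Section 1. Preliminaries.}

Let $X$ be the universal cover of $M$ and $\Gamma$ its deck group. Distances $d$ and segments $[x,y]$ refer to $g_0$ unless another metric is named. Let $\mathcal M_K$ be the set of $g\in\moo(M)$ that are $K$-bi-Lipschitz to $g_0$. Every compact subset of $\moo(M)$ has a neighborhood contained in some $\mathcal M_K$.

We shall use the following standard consequence of cocompactness.

\medskip
\noindent{\bf Fact 1.} {\it For a finite set $S\subset\Gamma$ and $C>0$, the set of $x$ with $d(x,sx)\le C$ for all $s\in S$ is compact modulo the centralizer of $S$.}

\medskip
Indeed, write $x=\delta y$ with $y$ in a compact fundamental domain. There are only finitely many possibilities for the tuple $(\delta^{-1}s\delta)_{s\in S}$.

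\subsection*{A. Combings.}

Call $\g\in\Gamma\setminus\{1\}$, with centralizer $Z$, {\it good} if:
\begin{enumerate}
\item[(G1)] $\g$ preserves the orientation of $X$;
\item[(G2)] some homomorphism $\chi:Z\to\Z$ has $\chi(\g)=1$;
\item[(G3)] $\delta\g^r\delta^{-1}=\g^s$ with $r\ne0$ implies $\delta\in Z$.
\end{enumerate}
Fix a good $\g$ and put $Q=X/Z$.

\begin{st}{Lemma 1.1}
(1) For $g\in\moo(M)$ and $r\le s$, the $g$-geodesic segment from $\g^rx$ to $\g^sx$ contains no point $\g^lx$ with $l\notin[r,s]$.

(2) For $l\ne0,1$, the distance from $\g^lx$ to $[x,\g x]$ tends to infinity as $x\to\infty$ in $Q$.
\end{st}

\begin{pf}
(1) The Busemann functions of the two ends of a $g$-axis of $\g$ are $g$-convex. The element $\g$ lowers one and raises the other by its translation length. So one of them is larger at $\g^lx$ than anywhere on the segment.

(2) Let $F$ be the union of the axes of $\g$, let $o\in F$ be nearest to $x$, and put $R=d(x,o)$. By Fact 1 and (G3), for $s\neq0$ the convex function $d(x,\g^sx)$ is proper on $Q$. It is constant on $F$. Hence $F/Z$ is compact, and the function grows at least linearly in $R$.

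Suppose that $y\in[x,\g x]$ is at bounded distance from $\g^lx$. Then $x$, $\g x$ and $y$ are all at distance $R+O(1)$ from $o$. The comparison inequality
\[d(o,y)^2\le\max\{d(o,x),d(o,\g x)\}^2-d(x,y)\,d(y,\g x)\]
gives $d(x,y)\,d(y,\g x)=O(R)$. Both factors grow linearly in $R$, so $R$ is bounded.
\end{pf}

Fix integers $i,j\ge2$ and put $P(x)=\{\g^{-i}x,\g^jx\}$. A {\it combing} is a continuous $Z$-equivariant family of paths
\[c_x:[0,1]\to X\setminus P(x),\qquad c_x(0)=x,\quad c_x(1)=\g x\qquad(x\in X).\]
By Lemma 1.1, the $g$-geodesics form a combing for each $g\in\moo(M)$. A homeomorphism $\phi$ of $X$ commuting with $\Gamma$ acts on combings by $(\phi^*c)_x=\phi^{-1}\circ c_{\phi x}$.

A {\it reference combing} is a combing $c^0$ such that $c^0_x(t)$ is uniformly Lipschitz in $x$, and the distance from $P(x)$ to $c^0_x$ tends to infinity as $x\to\infty$ in $Q$. The $g_0$-geodesics are an example.

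Given $c^0$, a family of combings is {\it admissible} if there is a compact subset of $Q$ such that, for $x$ outside it and every $c$ in the family, all segments $[c_x(t),c^0_x(t)]$ miss $P(x)$. The family is {\it bounded} if the lengths of these segments are uniformly bounded. Bounded families are admissible.

\begin{st}{Proposition 1.2}
Assume (a), (b) or (c). There are a good $\g$ and an integer $i_0\ge2$ such that, for $i,j\ge i_0$, there are combings $c^g$ depending continuously on $g\in\moo(M)$ with the following properties.
\begin{enumerate}
\item[(1)] $c^0=c^{g_0}$ is a reference combing, and $\{c^g:g\in\mathcal M_K\}$ is admissible for every $K$.
\item[(2)] If $\phi_u$ is a compact family of diffeomorphisms of $X$ commuting with $\Gamma$, then $c^{\phi_u^*g_0}$ and $\phi_u^*c^0$ are joined by a bounded homotopy of combings.
\end{enumerate}
If $M$ has rank one, then $Z=\langle\g\rangle$.
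\end{st}

The proof occupies parts B and C. Except for products, $c^g$ will be the combing by $g$-geodesics. For this choice continuity is clear and (2) is an equality, so only admissibility has to be checked.

\subsection*{B. Manifolds of Rank One.}

An element $a\in\Gamma\setminus\{1\}$ has {\it rank one} if an axis of $a$ bounds no flat half-plane. Let $o$ be a point of this axis and $a^\pm$ its endpoints in the visual compactification $\overline X$. We use the following results from \cite[III.3.1--3.4]{B2}.

\medskip
\noindent{\bf Fact 2.} {\it Let $a$ have rank one. As $r\to\infty$, $a^{\pm r}\to a^\pm$ uniformly on compact subsets of $\overline X\setminus\{a^\mp\}$. There is $R$ such that, if $\delta_\nu^{\pm1}o\to a^\pm$, then for large $\nu$ the element $\delta_\nu$ has rank one and its axes pass within $R$ of $o$; moreover $\delta_\nu^\pm\to a^\pm$. If $M$ has rank one, the endpoint pairs of rank one elements are dense in $\partial X\times\partial X$.}

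\medskip
Let $E(a)$ be the group of those $\delta$ with $\delta a^r\delta^{-1}=a^s$ for some $r,s\ne0$. It preserves the union of the lines parallel to the axis, which lies at bounded distance from the axis. So $E(a)$ is virtually cyclic. Being torsion free, it is cyclic. Thus an orientation preserving rank one element that is not a proper power is good, and it generates its centralizer.

\begin{st}{Lemma 1.3}
Let $a$ have rank one, let $b\notin E(a)$, and suppose both preserve orientation. For large $N$, the element $\g_N=a^Nba^N$ is good, has rank one and generates its centralizer. Moreover $\g_N^\pm\to a^\pm$.
\end{st}

\begin{pf}
For each $C$ there is $L$ with the following property:
\begin{equation}\label{pigeon}
d(\delta a^so,\langle a\rangle o)\le C\ \text{ for $L$ different integers $s$}\quad\Longrightarrow\quad\delta\in E(a).
\end{equation}
Indeed, the corresponding elements $a^{-s'}\delta a^s$ lie in a fixed finite set, so two of them coincide.

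In particular $ba^+\ne a^-$. Hence $(a^rba^s)^{\pm1}o\to a^\pm$ as $r,s\to\infty$, and Fact 2 applies to $a^rba^s$ for $r,s\ge N_0$, say. It remains to show that $\g_N$ is not a proper power.

Since $a^{-s}\g_Na^s=a^{N-s}ba^{N+s}$, every axis of $\g_N$ passes within $R$ of $a^so$ for $|s|\le N-N_0$. So it has a segment $\sigma$ of length $2N\ell-O(1)$ at bounded distance from $\langle a\rangle o$, where $\ell$ is the translation length of $a$. Suppose $\g_N=\delta^l$ with $l\ge2$, and take the axis to be an axis of $\delta$. Then $\delta$ translates it by at most $N\ell+O(1)$, so $\sigma\cap\delta\sigma$ has length at least $N\ell-O(1)$. For large $N$, (\ref{pigeon}) gives $\delta\in E(a)$. Then $b\in E(a)$, a contradiction.
\end{pf}

The lemma applies to the square of any rank one element, because the orientation preserving subgroup of $\Gamma$ is not cyclic.

\medskip
\begin{pf}[Proof of Proposition 1.2 in case (a)]
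Attach to $X$ the Floyd boundary of $\Gamma$, for an exponential scaling function with ratio close to $1$. By \cite{Ge,GP,Ka} this gives a metrizable compactification $\widehat X$ with two properties. The group $\Gamma$ acts on it as a convergence group with loxodromic elements. And $K$-bi-Lipschitz arcs in $X$ that avoid a large ball have uniformly small diameter in $\widehat X$.

A loxodromic $a$ has rank one, since otherwise its two fixed points would be joined by lines avoiding arbitrarily large balls. Replace $a$ by $a^2$ and choose $b$ as in Lemma 1.3. Loxodromic elements with a common fixed point have a common power \cite{Tu}, so $b$ moves the fixed pair of $a$ off itself. For large $N$, the element $\g=\g_N$ therefore maps the complement of a small neighborhood of the repelling point of $a$ into a small neighborhood of the attracting point. So $\g$ is loxodromic, and $\langle\g\rangle$ acts freely and cocompactly on the complement in $\widehat X$ of its two fixed points \cite{Tu}.

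Suppose that $y_\nu$ lies on a $K$-bi-Lipschitz arc and converges to a boundary point. The two halves of the arc cannot both keep meeting a fixed ball, for then $y_\nu$ would be bounded. So, along a subsequence, one endpoint of the arc has the same limit as $y_\nu$.

If admissibility fails, there are $g_\nu\in\mathcal M_K$, points $x_\nu\to\infty$ in $Q$ and $l\in\{-i,j\}$ with
\[\g^lx_\nu\in[\,c^{g_\nu}_{x_\nu}(t_\nu),\,c^0_{x_\nu}(t_\nu)\,].\]
After translating by powers of $\g$, we may assume that $x_\nu$ converges to a boundary point $\zeta$ not fixed by $\g$. Applying the previous paragraph twice gives $\g^l\zeta\in\{\zeta,\g\zeta\}$. This contradicts freeness.
\end{pf}

\begin{pf}[Proof of Proposition 1.2 in case (c), for $M$ of rank one]
Let $A\cong\Z^{n-1}$ be a subgroup of $\Gamma$. By the flat torus theorem, each $g$ has an $A$-invariant flat hyperplane $E_g$. The hyperplane $E=E_{g_0}$ bounds two closed convex half-spaces $E^\pm$.

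The union of the flats parallel to $E$ is at bounded distance from $E$, because $X$ contains no flat half-space. For $g\in\mathcal M_K$, the generators of $A$ move the points of $E_g$ by amounts bounded in terms of $K$. By Fact 1 and the compactness of $E/A$, the Hausdorff distance from $E_g$ to $E$ is bounded in terms of $K$. Since $E_g$ is $g$-convex, a $g$-geodesic with ends on $E$ stays uniformly close to $E$. Hence there is $C=C(K)$ such that a $g$-geodesic with ends in $E^\pm$ stays within $C$ of $E^\pm$.

By Fact 2 and Lemma 1.3, choose a good rank one $\g$ with $\g^\pm$ outside the closure of $E^\mp$ in $\overline X$. There is $s_0\ge1$ such that $\g^sE^+$ and $E^-$ have disjoint closures for all $s\ge s_0$. For each such $s$, the points within $C$ of both form a bounded set. Put $i_0=2s_0+2$.

After translating by a power of $\g$, we may assume $x\in E^+\cap\g E^-$. Then $x$ and $\g x$ lie in $\g^{-s_0}E^+$ and in $\g^{s_0+2}E^-$. So each segment $[c^g_x(t),c^0_x(t)]$ lies within $C$ of both these half-spaces. On the other hand, $\g^{-i}x\in\g^{1-i}E^-$ and $\g^jx\in\g^jE^+$. If the segment meets $P(x)$, it follows that $x$ lies in a fixed bounded set.
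\end{pf}

\subsection*{C. Manifolds of Higher Rank.}

Now let $M$ have rank at least two, and take $i_0=2$. Rank rigidity \cite{B1,BS} and Eberlein's splitting theorems \cite{E2} give the following.

\medskip
\noindent{\bf Fact 3.} {\it There are a splitting $X=\R^m\times X_1\times\dots\times X_q$ and a finite index subgroup $\Gamma_0$ that preserves the factors and acts on $\R^m$ by translations. The elements of $\Gamma_0$ acting trivially on all $X_\nu$ form a lattice $\Z^m\subset\R^m$. The quotient $\Gamma_0/\Z^m$ is a product of cocompact lattices $\Gamma_\nu$ of the $X_\nu$. Each $X_\nu$ is either nonflat of rank one, or a symmetric space of noncompact type and rank at least two in which $\Gamma_\nu$ is irreducible.}

\begin{st}{Lemma 1.4}
There is a good $\g$ whose axes fill a flat $F=\R^m\times F_1\times\dots\times F_q$. Its centralizer $Z$ acts on $F$ by translations, and $\g$ has a nonzero component in each factor of $X$ of positive dimension.
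\end{st}

\begin{pf}
In a rank one factor, let $F_\nu$ be a periodic geodesic parallel to no other geodesic. Such geodesics exist because the vectors of rank one form a nonempty open set, in which the periodic ones are dense \cite{B2}. In a symmetric factor, let $F_\nu$ be a periodic maximal flat \cite[\S8]{Mo}.

The stabilizer of $F$ in $\Gamma$ acts freely and cocompactly on $F$, so it is a Bieberbach group. Its translation lattice $A$ has rank at least two. Outside finitely many proper subspaces, a vector $v$ tangent to $F$ has the following properties:
\begin{itemize}
\item it has a nonzero component in each factor;
\item the lines of $X$ parallel to $v$ fill exactly $F$;
\item no nontrivial holonomy element sends $v$ to $\pm v$.
\end{itemize}
For the last property, note that $-1$ is not in the holonomy, because the action is free.

The orientation character of $X$ vanishes on some nonzero class of $A/2A$. Choose a vector in that class outside the exceptional subspaces. It is an odd multiple of a primitive vector $\g\in A$, which satisfies (G1). If $\delta\g^r\delta^{-1}=\g^s$ with $r\ne0$, then $\delta$ preserves $F$ and the direction of $\g$ up to sign, so $\delta\in A$. Thus $Z=A$, and (G2) and (G3) follow.
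\end{pf}

\begin{pf}[Proof of Proposition 1.2 in case (b)]
If $q=0$, then $Q$ is compact and every family is admissible.

Suppose $m=0$ and $q=1$. By the rigidity theorem of Gromov and Eberlein \cite{BGS,E1}, for each $g\in\moo(M)$ there is a $\Gamma$-equivariant affine diffeomorphism $f_g:(X,g)\to(X,g_0)$. It is at finite distance from the identity. Comparing lengths of long geodesics shows that it is $K$-Lipschitz if $g\in\mathcal M_K$. So, for a fixed point $o$, the generators of $\Gamma$ move $f_g(o)$ by amounts bounded in terms of $K$. As $\Gamma$ has trivial center, Fact 1 bounds $d(f_go,o)$, and hence bounds $d(f_gx,x)$ for all $x$. Therefore the geodesic combings $c^g=f_g^*c^0$, $g\in\mathcal M_K$, form a bounded family.

In the remaining cases write $X=Y\times Y'$, where $Y=\R^m$ if $m>0$ and $Y=X_1$ otherwise. The group $Z$ preserves this splitting, since it acts on $F$ by translations. To a product decomposition of $X$ associate the map $\omega:X\times X\to X$ that takes the first coordinate from its first argument and the second coordinate from its second. Let $\omega_0$ belong to $Y\times Y'$. We construct, continuously in $g$, a $Z$-invariant decomposition with $\omega_{g_0}=\omega_0$ and
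\begin{equation}\label{close}
d(\omega_g,\omega_0)\le C(K)\qquad\text{for }g\in\mathcal M_K.
\end{equation}

{\it The case $m=0$.} By \cite{GW,LY}, the splitting $\Gamma_0=\Gamma_1\times(\Gamma_2\times\dots\times\Gamma_q)$ of this centerless group comes from a Riemannian splitting of $(X,g)$. This defines $\omega_g$. The function $d(\omega_g,\omega_0)$ is $\Gamma_0\times\Gamma_0$-invariant, and $d_g(\omega_g(x,y),x)\le d_g(x,y)$. This gives (\ref{close}).

Moreover, $\omega_g$ is the only $g$-affine map at finite distance from $\omega_0$ with $\omega_g(x,x)=x$. Indeed, the distance between two such maps is a bounded convex function on $X\times X$ with a zero, so it vanishes. Uniqueness implies that $\omega_g$ is $Z$-equivariant and natural under diffeomorphisms commuting with $\Gamma$. Together with the Arzel\`a--Ascoli theorem, it also implies continuity in $g$.

{\it The case $m>0$.} The elements of $\Z^m$ have bounded displacement, so they are Clifford translations of $(X,g)$. Their displacement vector fields are parallel, and generate an action $T^g$ of $\R^m$ extending that of $\Z^m$. This action is continuous in $g$ and commutes with $Z$. Let $p:X\to Y$ be the projection and put
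\[p_g(x)=\int_{[0,1]^m}\big(p(T^g_wx)-w\big)\,dw .\]
The integrand is periodic in $w$, so $p_g(T^g_vx)=p_g(x)+v$. Thus $p_g$ and the orbit projection decompose $X$ as a product, $Z$-invariantly, with
\[\omega_g(x,y)=T^g_{p_g(x)-p_g(y)}\,y.\]
On $\mathcal M_K$ the difference $p_g-p$ is bounded. So is $d(T^g_vy,T^{g_0}_vy)$, because the two actions agree on $\Z^m$. This gives (\ref{close}).

In both cases, no $\g^l$ with $l\ne0$ fixes a point of either factor. Otherwise $\omega_g(\g^{lN}x,x)$ or $\omega_g(x,\g^{lN}x)$ would be independent of $N$ for some $x$, contrary to (\ref{close}) and Lemma 1.4.

Let $\rho_x$ be the $g_0$-geodesic from $x$ to $\g x$. Define $c^g_x$ to be the path $\omega_g(\rho_x(\cdot),x)$ followed by the path $\omega_g(\g x,\rho_x(\cdot))$. Each of its points shares a coordinate with $x$ or with $\g x$. So it misses $P(x)$, and it would do so for any other path $\rho_x$ with the same ends. By (\ref{close}), the family $c^g$, $g\in\mathcal M_K$, is bounded.

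To see that $c^0$ is a reference combing, let $x=(y,y')$ be far from $F$. Say $y$ is far from the projection of $F$ to $Y$. Apply Lemma 1.1(2) to $(y,o')$, with $o'$ in the projection of $F$ to $Y'$. It shows that $\g^ly$ is far from $[y,\g y]$, which is the projection of $c^0_x$ to $Y$.

Finally let $g=\phi_u^*g_0$. Then $\phi_u^*c^0$ is given by the formula for $c^g$, with $\phi_u^*\rho$ in place of $\rho$ and, if $m>0$, with $p\circ\phi_u$ in place of $p_g$. Interpolating geodesically between the paths and linearly between the functions proves (2).
\end{pf}

\subsection*{D. Two Linking Invariants.}

Let $\mathcal L\to Q$ be the bundle whose fiber at $x$ is the space of loops in $X\setminus P(x)$ based at $x$. The fiber is homotopy equivalent to $\Omega(\bS^{n-1}\vee\bS^{n-1})$.

Let $B$ be a closed stably framed $k$-manifold and $c_u$, $u\in B$, an admissible family. Following $c_{u,x}$ and returning along $c^0_x$ gives a family of sections of $\mathcal L$. Outside a compact subset of $Q$ these loops contract canonically: slide $c_{u,x}$ to $c^0_x$ along segments, then shrink along $c^0_x$. Using a cutoff function, we obtain sections $\lambda_u$ that are constant loops outside a compact set. Their homotopy class, through such sections, is independent of the cutoff and is invariant under admissible homotopies.

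Let $R_-(x)$ be the open ray that prolongs $[x,\g^{-i}x]$ beyond $\g^{-i}x$. Let $R_+(x)$ be the open ray that prolongs $[x,\g^jx]$ beyond $\g^jx$. By Lemma 1.1(1) these are disjoint closed submanifolds of $X\setminus P(x)$. They miss $x$.

By (G1), $\g$ is represented by the core of an embedded solid torus $T=\bS^1\times\D^{n-1}\subset M$. Let $\tT=\R\times\D^{n-1}$ be the component of its preimage with stabilizer $\langle\g\rangle$. We call the first coordinate the {\it height}, and $\e$ denotes the unit vertical vector. Thus $\g x=x+\e$ on $\tT$. The torus $T$ embeds in $Q$. By (G2), its projection to $\bS^1$ extends to $Q$. So there is a properly embedded co-oriented hypersurface $H\subset Q$ that meets $T$ exactly in the meridian disc at height $3/4$.

After a small perturbation,
\[\{(u,x,t)\in B\times H\times(0,1):\ \lambda_{u,x}(t)\in R_-(x)\}\]
is a closed $(k+1)$-manifold. Parallel transport identifies the normal bundle of $R_-(x)$ stably with $T_xQ$, and so with $T_xH$. Hence this manifold is stably framed. For $j=i$, denote its class by
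\[\mu_i\in\pi^s_{k+1}.\]

If $k=n-4$, let $\theta_{i,j}$ be the intersection number that counts the points of
\[\{(u,x,t_1,t_2):\ x\in Q,\ \ 0<t_2<t_1<1,\ \ \lambda_{u,x}(t_1)\in R_-(x),\ \ \lambda_{u,x}(t_2)\in R_+(x)\}.\]
There are $2n-2$ unknowns and $2n-2$ equations. The solution set is compact, because the rays are closed, are disjoint and miss $x$. The count lies in $\Z$ if $Q$ is orientable, and in $\Z_2$ otherwise.

The same constructions over a bordism show that $\mu_i$ and $\theta_{i,j}$ are bordism invariants of admissible families. Apply them to the combings $c^g$, giving spheres their bounding framings.

\begin{st}{Proposition 1.5}
Let $i,j\ge i_0$. For $k\ge1$, the invariant $\mu_i$ is a homomorphism on $\pi_k\moo(M)$, and so is $\theta_{i,j}$ if $k=n-4$. For $k=0$ and $B$ a point, they are locally constant functions on $\moo(M)$.
\end{st}

\begin{pf}
Compact families of metrics give admissible families of combings. So the invariants factor through the framed bordism groups of $\moo(M)$, which gives the first assertion. Near a given metric, the sections $\lambda$ vary continuously and have a common compact support. Nearby sections are therefore homotopic, which gives the second.
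\end{pf}

\subsection*{E. Localization in a Solid Torus.}

Let $\phi_u$, $u\in B$, be diffeomorphisms of $T$ supported in a compact subset of the interior. Extend them to $M$ by the identity. Lift them to $X$ so that they are the identity outside the {\it tubes} $\delta\tT$, $\delta\in\Gamma$. These lifts commute with $\Gamma$.

For $x\in\tT$ put
\[y(t)=\phi_u^{-1}(\phi_ux+t\e),\qquad V_-(x)=\{x-\sigma\e:\sigma>i\},\qquad V_+(x)=\{x+\sigma\e:\sigma>j\}.\]
We regard the condition $y\in V_\pm(x)$ as $n-1$ equations, which say that $y$ and $x$ have the same $\D^{n-1}$-coordinate. The {\it index} of a system of equations with compact solution set is the framed bordism class of the solution set of a small transverse perturbation.

\begin{st}{Proposition 1.6}
Up to signs independent of $\phi$, the invariants of the family $\phi_u^*g_0$ are as follows.
\begin{enumerate}
\item[(1)] $\mu_i$ is the index of the system $y(t)\in V_-(x)$, where $x\in\tT$ has height $3/4$ and $0<t<1$.
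\item[(2)] $\theta_{i,j}$ is the index of the system $y(t_1)\in V_-(x)$, $y(t_2)\in V_+(x)$, where $x\in T$ and $0<t_2<t_1<1$. It is reduced mod $2$ if $Q$ is not orientable.
\end{enumerate}
\end{st}

\begin{pf}
{\it Step 1: straightening the combing.} Since $n\ge4$, the space of paths from $x$ to $\g x$ in $X\setminus P(x)$ is simply connected. As $T\simeq\bS^1$, there is a homotopy, compactly supported in $Q$, from $c^0$ to a combing $c$ with $c_x(t)=x+t\e$ on $\tT$. By Proposition 1.2(2), we may compute with $\phi_u^*c$.

{\it Step 2: discarding the points outside $T$.} Call the tubes $\delta\tT$ with $\delta\in Z$ {\it principal}. By (G3), every other tube $U$ is disjoint from $\g^lU$ for all $l\ne0$.

Each tube has coordinates $\R\times\D^{n-1}\subset\R^n$, defined up to vertical translation. In these coordinates extend $\phi_u|_U$ to $\R^n$ by the identity. For $o\in U$ consider the Alexander isotopy
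\[y\mapsto o+s\big(\phi_u(o+(y-o)/s)-o\big),\qquad 0<s\le1,\]
which is the identity at $s=0$. Since $U$ is convex, these are homeomorphisms of $U$ fixing $\partial U$. They move points by uniformly bounded amounts.

Choose continuous maps $o_U:X\to U$ with $o_{\delta U}(\delta x)=\delta o_U(x)$ for $\delta\in Z$. For nonprincipal $U$ require that
\[o_U(x)=\g^lx\quad\text{whenever }\g^lx\in U\text{ and }l\in\{-i,0,1,j\}.\]
These conditions are imposed on disjoint closed sets, and the stabilizer of $U$ acts on the convex set $U$ by translations. So the maps exist, by Tietze's theorem and a partition of unity.

Let $\Phi=\Phi_{u,x,s}$ be the homeomorphism of $X$ that equals, on each tube $U$, the stage $s$ of the isotopy centered at $o_U(x)$. If $x$ is not interior to a principal tube, then $\Phi(\g^lx)=\g^l\Phi(x)$ for $l\in\{-i,0,1,j\}$. Hence $\Phi^{-1}\circ c_{\Phi(x)}$ is a path from $x$ to $\g x$ missing $P(x)$. It is $(\phi_u^*c)_x$ at $s=1$ and $c_x$ at $s=0$.

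If $x$ lies on the boundary of a principal tube, this path is vertical for all $s$. So we may keep $(\phi_u^*c)_x$ unchanged inside the principal tubes. We obtain a bounded homotopy from $\phi_u^*c$ to the combing that equals $t\mapsto y(t)$ over $T$ and equals $c$ elsewhere. The sections $\lambda_u$ can therefore be taken to have support in $T$, where they follow $y(t)$ and return vertically.

{\it Step 3: replacing $R_\pm$ by $V_\pm$.} The Pontryagin--Thom maps $X\setminus P(x)\to\bS^{n-1}$ of $R_-(x)$ and of $V_-(x)$ both have degree $\pm1$ around $\g^{-i}x$ and degree $0$ around $\g^jx$. So they are homotopic up to sign. Since $H\cap T$ is a disc, this homotopy can be chosen continuously in $x$, and the framings agree up to sign. The vertical return path misses $V_\pm(x)$. This gives (1).

For (2), counting pairs $t_2<t_1$ with either pair of rays defines a class in $H^{2n-4}(\mathcal L|_T)$, relative to the constant loops. The homology of the fiber is the tensor algebra on two classes $w_-,w_+$ of degree $n-2$, one for each point of $P(x)$. Both cohomology classes take the value $\pm1$ on $w_+w_-$ and vanish on the other three products. So they agree on a fiber, up to sign. The fiber has no cohomology in degree $2n-5$, because $n\ge4$. By the Wang sequence the classes agree over $T\simeq\bS^1$.
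\end{pf}

\section*{Section 2. Proof of the Main Theorem.}

We construct families $\phi_u$ for which the systems of Proposition 1.6 can be solved. The parameter $u$ ranges over $I^k$, where $I=[0,1]$, and $\phi_u$ is the identity near $\partial I^k$. The first lemma is the barbell construction of \cite[\S2]{BG2}. We write $\DIFF_c$ for compactly supported diffeomorphisms.

\begin{st}{Lemma 2.1}
Let $a,q\ge1$ and $a+q\le n-1$. Let $N$ be the interior of the boundary connected sum
\[(\bS^a\times\D^{n-1-a})\ \natural\ (\bS^{n-1-q}\times\D^q),\]
and let $\Delta$ and $\Delta'$ be fiber discs of the two summands. There is a homomorphism $\alpha\mapsto\psi$ from $\pi_{k+1+q}(\bS^a)$ to $\pi_{k+1}\DIFF_c(N)$ such that
\[\{(u,\xi,z)\in I^k\times I\times\Delta':\ \psi_{u,\xi}(z)\in\Delta\}\]
is a Pontryagin manifold for $\pm\alpha$.
\end{st}

\begin{pf}
The boundary connected sum is $\D^{q-1}\times Y$, where $Y$ is $\bS^a\times\D^{n-q-a}\subset\R^{n-q}$ with a small ball removed. View $\alpha$ as a family of loops in $\bS^a$, parametrized by $I^{k+1}\times\D^{q-1}$ and constant near the boundary. Push a neighborhood of the ball around each loop by translations. Isotopy extension gives a family of diffeomorphisms of $Y$, and these assemble to $\psi$. This is the connecting homomorphism of the isotopy extension fibration.

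The disc $\Delta'$ is the product of $\D^{q-1}$ with an arc from the ball to the outer boundary. After the push, the projection of this arc to $\bS^a$ is homotopic to the given loop, continuously in all parameters. Finally, $\Delta$ is a fiber of the projection to $\bS^a$.
\end{pf}

\subsection*{Placing a Barbell in the Solid Torus.}

Let $\iota:N\to\operatorname{int}\D^{n-1}$ be an immersion whose multiple points form finitely many {\it crossings}. A crossing consists of two disjoint open sets $U,U'\subset N$ that $\iota$ identifies with one product of open discs, with coordinates $(v,w)$, as in a plumbing. That is, $U$ is part of a tubular neighborhood with base direction $v$ and fiber direction $w$, and in $U'$ the roles are exchanged.

Let $\kappa:U\to U'$ be the identification. Its graph is closed in $N\times N$. The formula
\begin{equation}\label{plumb}
\big((sv,w),(v,sw)\big)\in U\times U',\qquad 1\ge s\ge0,
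\end{equation}
deforms this graph, properly in $N\times N$, to the product of a fiber disc of $U$ and a fiber disc of $U'$.

Let $h:N\to\R$ be smooth. Suppose that at each crossing $h=0$ on $U$, and $h$ is a positive constant on $U'$ whose distance from $\Z$ is at least $1/4$. We call $U$ the {\it lower} sheet and $U'$ the {\it upper} sheet. With $\eps=1/100$, the map
\[N\times(0,1)\to T,\qquad(z,\xi)\mapsto\big(h(z)+\eps\xi\bmod1,\ \iota z\big)\]
is an open embedding. A point of $\tT$ over the image of $(z,\xi)$ is said to have {\it label} $(z,\xi)$.

Given $\psi$ as in Lemma 2.1, define $\phi_u(z,\xi)=(\psi_{u,\xi}z,\xi)$, and let $\phi_u$ fix the unlabeled points. From now on we omit $u$ from the notation. Let $\tau(x)$ be the height of $\phi x$ minus the height of $x$. Thus
\[\tau(x)=h(\psi_\xi z)-h(z)\]
if $x$ has label $(z,\xi)$, and $\tau(x)=0$ if $x$ is unlabeled.

\subsection*{The Computations.}

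\begin{st}{Proposition 2.2}
Let $a\ge2$ and $n\ge2a+1$. For $r\ge1$ there are homomorphisms
\[\phi^r:\pi_{k+1+a}(\bS^a)\to\pi_k\DIFF_c(\operatorname{int}T)\]
with the following property. For $i\ge i_0$, the invariant $\mu_i$ of $\phi^r(\alpha)^*g_0$ is $0$ if $i>r$, and is $\pm\,i\,\alpha^s$ if $i=r$. Here $\alpha^s$ is the stable class of $\alpha$.
\end{st}

\begin{pf}
Take round spheres $\bS^a$ and $\bS^{n-1-a}$ in $\D^{n-1}$ that meet transversally in two points, and join them by an arc otherwise disjoint from both. Thickening gives an immersion of the manifold $N$ of Lemma 2.1, with $q=a$, that has two crossings. Let the lower sheets belong to $\bS^a$. Let $h=r+1/2$ on the first upper sheet and $h=1/2$ on the second. This defines $\phi=\phi^r(\alpha)$. Below, $U,U',\kappa$ refer to the first crossing.

Let $i\ge r$. A solution of the system in Proposition 1.6(1) consists of $x$ at height $3/4$ and $y=x-\sigma\e$ with $\phi y=\phi x+t\e$, $\sigma>i$ and $t>0$. Hence
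\[\tau(y)-\tau(x)=\sigma+t>i.\]

Suppose $x$ is unlabeled. Then $y$ and $\phi y$ lie on the vertical line through $x$, and $\tau(y)>i$. So $y$ moves from the sheet $U$ to the sheet $U'$, and $\sigma+t=r+1/2$. This forces $i=r$ and $t<1/2$. But comparing the heights of $x$ and $\phi y$ shows that $t$ is within $\eps$ of $3/4$ modulo $1$. So this case does not occur.

Thus $x$ has a label $(z,\xi)$. The point $z$ lies in no crossing, since $h(z)+\eps\xi\equiv3/4$. If $y$ were unlabeled, then $\phi x$ would lie on the vertical line through $x$, giving $\psi_\xi z=z$ and $\tau(x)=\tau(y)=0$. So $y$ has a label $(z,\xi')$, with the same $z$.

The points $\psi_\xi z$ and $\psi_{\xi'}z$ have the same image under $\iota$, and their $h$-values differ by $\sigma+t>i$. This is impossible if $i>r$. If $i=r$, it gives $\sigma+t=i+1/2$. Since $\sigma\equiv\eps(\xi-\xi')$ modulo $1$, the solutions are exactly the tuples $(u,z,\xi,\xi')$ with
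\[\psi_{\xi'}z=\kappa\psi_\xi z,\qquad\xi'<\xi,\qquad f:=h(z)+\eps\xi\in\tfrac34+\Z.\]
Near them we have $t=1/2-\eps(\xi-\xi')$, and the equations read
\[\Psi:=\iota(\psi_{\xi'}^{-1}\kappa\psi_\xi z)-\iota z=0.\]

Now drop the condition on $f$. Let $C$ be the set of all $(u,z,\xi,\xi')$ with $0\le\xi'\le\xi\le1$ and $\psi_{\xi'}z=\kappa\psi_\xi z$. It is compact, because $z$ must lie in the support of $\psi$ and the graph of $\kappa$ is closed. It is the zero set of $\Psi$ in a neighborhood, which we frame by the local coordinates $(u,f,\iota z,t)$. These are the coordinates $(u,x,t)$ of the original system.

The set $C$ meets the boundary of the triangle $0\le\xi'\le\xi\le1$ in two disjoint pieces. On the first, $\xi=1$, $z\in U$ and $f=\eps$. On the second, $\xi'=0$, $z\in U'$ and $f$ is within $\eps$ of $i+1/2$. After perturbation, $C$ is a framed bordism between these pieces. The level set $f=3/4+l$ is framed bordant to the first piece for $l=0,\dots,i-1$, with one sign for all these $l$. For every other integer $l$ it bounds. So $\mu_i$ is $\pm i$ times the index of the first piece.

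The first piece is given by $\psi_{\xi'}^{-1}\kappa z=z$, in the coordinates of $U$. It is the intersection of the family of graphs $\{(\psi_{\xi'}^{-1}z',z')\}$ with the graph of $\kappa$. Deform the latter by (\ref{plumb}). The intersection stays compact, since $U\cap U'=\emptyset$ and $\psi$ has compact support. At the end the conditions are $z'\in\Delta'$ and $\psi_{\xi'}^{-1}z'\in\Delta$. The family $\psi^{-1}$ represents the negative of $\psi$, so Lemma 2.1 shows that the index is $\pm\alpha^s$.
\end{pf}

Next let $k=n-4$ and fix $i=i_0$. Normalize the signs of the invariants $\theta$ so that Proposition 1.6(2) is an equality, and put
\[\theta'_j=\theta_{i,j}-\theta_{i+1,j}.\]

\begin{st}{Proposition 2.3}
For $r\ge i+3$ there is $\phi^r\in\pi_{n-4}\DIFF_c(\operatorname{int}T)$ such that the invariant $\theta'_j$ of $(\phi^r)^*g_0$ is $0$ if $j>r$, and is $\pm1$ if $j=r$.
\end{st}

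\begin{pf}
Take two round $(n-2)$-spheres bounding disjoint balls in $\D^{n-1}$. Join their two most distant points by a straight bar, which crosses each sphere once on the way. Thickening gives an immersion of the manifold $N$ of Lemma 2.1, with $a=n-2$ and $q=1$. It has two crossings $\kappa_\nu:U_\nu\to U'_\nu$, $\nu=1,2$, where $U_\nu$ belongs to the $\nu$-th sphere and $U'_\nu$ to the bar. Let $h=D_\nu$ on $U'_\nu$, with
\[D_1=i+\tfrac14,\qquad D_2=r+\tfrac14.\]
Let $\alpha$ generate $\pi_{n-2}(\bS^{n-2})$. This defines $\phi=\phi^r$.

Let $j\ge r$. By Proposition 1.6, $\theta'_j$ counts the triples $x$, $y_1=x-\sigma_1\e$, $y_2=x+\sigma_2\e$ with
\[\phi y_\nu=\phi x+t_\nu\e,\qquad i<\sigma_1<i+1,\qquad\sigma_2>j,\qquad0<t_2<t_1<1.\]
For such a triple put
\[G_1=\tau(y_1)-\tau(x)=\sigma_1+t_1,\qquad G_2=\tau(x)-\tau(y_2)=\sigma_2-t_2.\]
Then
\begin{equation}\label{gaps}
0<G_1<i+2<G_2,\qquad G_1+G_2>i+j.
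\end{equation}
In particular $\tau$ takes three distinct values on the triple, and they are not equally spaced.

{\it Locating the solutions.} If one of the three points were unlabeled, $\phi$ would keep all three on their vertical line. Then the values of $\tau$ would lie in one set $\{0,\pm D_\nu\}$, which is excluded. So all three are labeled.

For $\tau$ to take three values, both the initial and the final vertical line must pass through crossings. Let $D'$ and $D''$ be the values of $h$ on their upper sheets. According to the sheets on which a point starts and ends, $\tau$ equals $0$, $D''$, $-D'$ or $D''-D'$. Unequal spacing gives $D'\ne D''$. The difference of two of these four numbers is at most $D_2<i+j$, except for $D''-(-D')=i+r+1/2$.

By (\ref{gaps}), there are therefore no solutions if $j>r$. If $j=r$, then $y_1$ moves from a lower sheet to an upper one, $y_2$ moves from an upper sheet to a lower one, $G_1=D_1$ and $G_2=D_2$.

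It follows that $t_2<t_1<1/4$ and that $\sigma_2=r+1/4+t_2$ is not within $\eps$ of an integer. So $x$ does not start on the sheet of $y_2$. Hence $x$ moves from a lower sheet to a lower one, $D''=D_1$ and $D'=D_2$.

Let $(z,\xi)$, $(z,\xi_1)$ and $(\kappa_2z,\xi_2)$ be the labels of $x$, $y_1$ and $y_2$. Comparing heights gives
\[\sigma_1=i+\eps(\xi-\xi_1),\qquad t_1=\tfrac14-\eps(\xi-\xi_1),\qquad t_2=\eps(\xi_2-\xi).\]
Thus the solutions are exactly the tuples $(u,z,\xi_1,\xi,\xi_2)$ with $\xi_1<\xi<\xi_2$ and
\begin{equation}\label{system}
(\psi_\xi z,\ \psi_{\xi_1}z)\in\operatorname{graph}\kappa_1,\qquad(z,\ \psi_{\xi_2}^{-1}\psi_\xi z)\in\operatorname{graph}\kappa_2.
\end{equation}
Near the solutions, the original equations are $\psi_{\xi_1}^{-1}\kappa_1\psi_\xi z=z$ and $\psi_{\xi_2}^{-1}\psi_\xi z=\kappa_2z$. Since $\psi_{\xi_1}$ preserves orientation, $\theta'_r$ is the intersection number of (\ref{system}), up to an overall sign.

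{\it Counting the solutions.} Deform both graphs by (\ref{plumb}). The four sheets are pairwise disjoint. So throughout the deformation the four points in (\ref{system}) lie in the support of $\psi$, and no solution reaches the boundary of the simplex $0\le\xi_1\le\xi\le\xi_2\le1$. The intersection number is therefore unchanged. The system becomes
\[z\in\Delta_2,\qquad\psi_\xi z\in\Delta_1,\qquad\psi_{\xi_1}z\in W_1,\qquad\psi_{\xi_2}^{-1}\psi_\xi z\in W_2.\]
Here $\Delta_\nu$ is a fiber arc of the $\nu$-th thickened sphere, and $W_\nu$ is a cross-section of the bar. Each $W_\nu$ separates $\Delta_1$ from $\Delta_2$ in $N$.

By Lemma 2.1, the first two conditions have algebraically $\pm1$ solution $(u,z,\xi)$. Fix a solution. The paths
\[\xi_1\mapsto\psi_{\xi_1}z\quad(0\le\xi_1\le\xi),\qquad\xi_2\mapsto\psi_{\xi_2}^{-1}\psi_\xi z\quad(\xi\le\xi_2\le1)\]
both run from $z\in\Delta_2$ to $\psi_\xi z\in\Delta_1$. They cross $W_1$ and $W_2$, respectively, algebraically once, with signs independent of the solution. So the intersection number is $\pm1$.
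\end{pf}

\subsection*{Conclusion of the Proof.}

\begin{st}{Theorem 2.4}
Let $M$ and $g_0$ be as in the Main Theorem. Let $k\ge1$, $a\ge2$ and $n\ge2a+1$. If a finite subgroup $A\subset\pi_{k+1+a}(\bS^a)$ injects into $\pi^s_{k+1}$, then the image of $\pi_k(\Lambda_{g_0})$ in $\pi_k\moo(M)$ contains $A^\infty$.
\end{st}

\begin{pf}
Sum the homomorphisms $\phi^r|_A$ of Proposition 2.2 over all $r\ge i_0$ prime to $|A|$. This gives a homomorphism $A^\infty\to\pi_k\DIFF(M)$. Let $(\alpha_r)$ be nonzero, and let $i$ be the largest index with $\alpha_i\ne0$. On the image of $(\alpha_r)$ in $\pi_k\moo(M)$, the homomorphism $\mu_i$ takes the value $\pm\,i\,\alpha_i^s\ne0$.
\end{pf}

\begin{pf}[Proof of the Main Theorem]
The Hopf class $\eta\in\pi_3(\bS^2)$, the generator of $\pi_4(\bS^2)\cong\Z_2$, and the elements of order $p$ in $\pi_{2p}(\bS^3)$ are stably nontrivial \cite{To}. Theorem 2.4 with $a=2$ and $a=3$ gives (ii) and (iii). With $a=k+3$ it gives Remark 2.

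For (i) with $n\ge5$, apply Proposition 2.2 with $k=0$ and $\alpha=\eta$. For odd $r>r'\ge i_0$, the locally constant function $\mu_r$ is nonzero at $(\phi^r)^*g_0$ and zero at $(\phi^{r'})^*g_0$. So these metrics lie in different components. For $n=4$, the same argument applies with Proposition 2.3 and $\theta'_r$.

For (iv), Proposition 2.3 shows that the matrix of values of the $\theta'_j$ on the classes $(\phi^r)^*g_0$ is triangular, with $\pm1$ on the diagonal. Hence $\pi_{n-4}\moo(M)$ has infinitely many homomorphisms to $\Z_2$, and is not finitely generated. If $M$ is orientable or has rank one, then $Q$ is orientable. In that case the $\theta'_j$ are integer valued, and the classes generate $\Z^\infty$.
\end{pf}

\section*{Appendix A. Metrics without Conjugate Points.}

\begin{st}{Theorem A.1}
Let $g_0\in\moo(M)$, let $n\ge5$, and assume (a). Then (i), (ii) and (iii) hold for every $\DIFF(M)$-invariant space of metrics without conjugate points that contains $g_0$.
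\end{st}

\begin{pf}
To define $\mu_i$, use paths from $x$ to $\g^ix$ that avoid the single point $\g^{-i}x$. If $g$ has no conjugate points, the $g$-geodesic from $x$ to $\g^ix$ is unique, minimizing, and continuous in $g$ and $x$. It avoids $\g^{-i}x$, because $d_g(x,\g^{-i}x)=d_g(x,\g^ix)$.

Lemma 1.1(2) holds for $\g^i$ with the same proof. The proof of admissibility in case (a) used only that $g$-geodesics are $K$-bi-Lipschitz arcs. So $\mu_i$ is defined on the space of metrics without conjugate points, and Proposition 1.5 holds for it.

The proof of Proposition 1.6(1), with $l\in\{-i,0,i\}$, gives the same system as before, but with $0<t<i$. The proof of Proposition 2.2 did not use the bound $t<1$. So $\mu_i$ takes the same values on the families $\phi^r(\alpha)$ with $r\le i$, and the conclusions follow as in Section 2.
\end{pf}

Metrics with Anosov geodesic flow have no conjugate points \cite{Kl}. Hence, on a closed negatively curved manifold of dimension at least five, they too form a space with infinitely many components.

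\end{document}
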